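\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand\Z{\mathbf{Z}}
\newcommand\F{\mathbf{F}}
\newcommand\E{\mathbf{E}}
\newcommand\HH{\mathbf{H}}
\newcommand\I{\mathbf{I}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{A polynomial sum-product theorem in arbitrary rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finite subset of a ring with $|A+A|,|A+A\cdot A|\le K|A|$. Tao described such sets, with polynomial bounds, when $A-A$ has few zero divisors. With no hypothesis on zero divisors, characteristic or dimension, we show that $A$ is covered by $K^{O_\delta(1)}$ cosets of a subring which has a nilpotent ideal of index at most $|A|^{1+\delta}$. In a torsion-free ring the subring is itself nilpotent, of rank $O(\log K)$. We deduce a sum-product estimate that is uniform over all finite semisimple rings.
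\end{abstract}

\maketitle

\section{Introduction}

\subsection{The sum-product phenomenon}

Rings in this paper are associative, but may lack commutativity or an identity. For subsets $A,B$ of a ring $R$ we write $A+B$ and $A\cdot B$ for the sets of sums and of products. For additive subgroups $U,V$ we write $UV$ for the additive group generated by $U\cdot V$, and $\langle V\rangle$ for the subring generated by $V$. Subgroups and cosets are always additive.

The sum-product problem asks which finite sets are nearly closed under both operations. Finite subrings are one source of examples, and nilpotent rings are another. For instance,
$$A=\{at+bt^2:|a|\le n,\ |b|\le n^2\}\subset\Z[t]/(t^3)$$
has $|A+A|,|A+A\cdot A|=O(|A|)$, although the ambient ring has no non-zero finite subring.

\subsection{Prior results}

The subject began with Erd\H{o}s and Szemer\'edi \cite{es} in $\Z$, and reached prime fields in \cite{bkt}, \cite{bgk}. Tao \cite{tao} treated general rings. His first theorem says that if $|A+A\cdot A|\le K|A|$ and $|A\cdot A|\ge|A|/K$ with $K\ge2$, then either $A$ lies in a subring of size $K^{O(1)}|A|$, or $A-A$ contains $K^{-O(1)}|A|$ zero divisors. In the second case it gives no structure.

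That case has been studied in particular rings. Bourgain \cite{bourgain} dealt with $\Z/q\Z$, Chang \cite{chang} with real matrices of fixed size, and \cite{kkpsv} with large sets of matrices over finite fields. The last section of \cite{tao} considers finite-dimensional algebras, with exponents that depend on the dimension.

Building on \cite{kru}, Krupi\'nski and Machado \cite{km} proved a qualitative theorem in all rings: a finite $K$-approximate subring is covered by $O_K(1)$ cosets of a subring which is nilpotent modulo a small ideal. Their bound on the number of cosets is ineffective, and they ask for a polynomial one.

\subsection{New results}

We obtain a polynomial bound in every ring. By the sum set estimates, the hypotheses below follow from those of Tao after replacing $K$ by $K^{O(1)}$.

\begin{theorem}[Polynomial sum-product theorem]\label{main}
For each $\delta>0$ there is $C_\delta$ with the following property. Let $A$ be a finite non-empty subset of a ring $R$, with $|A+A|,|A+A\cdot A|\le K|A|$ for some $K\ge2$. Then there are a subring $S$ of $R$ and a nilpotent ideal $N$ of $S$ such that:
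\begin{itemize}
\item[(i)] (Covering) $A$ is covered by at most $K^{C_\delta}$ cosets of $S$.
\item[(ii)] (Small semisimple quotient) $S/N$ is finite and semisimple. For some $a\in A$, the image $A'$ of $(A-a)\cap S$ in $S/N$ satisfies
$$|S/N|\le|A'|^{1+\delta}\le|A|^{1+\delta}.$$
\end{itemize}
\end{theorem}

\begin{theorem}[Torsion-free rings]\label{tf}
Let $A,R,K$ be as above, and suppose that $(R,+)$ is torsion-free. Then $A$ is covered by $K^{O(1)}$ cosets of a subring $S$ with $(S,+)\cong\Z^r$ and $S^{r+1}=0$, where $r=O(\log K)$. The constants are absolute.
\end{theorem}

For torsion-free rings, including real and complex matrix rings of all sizes, this makes the covering in \cite{km} polynomial and the nilpotency class logarithmic. The number of cosets and the rank are optimal up to the implied constants. This is shown by $\{1,\dots,K\}\subset\Z$, and by a large box in $\Z^r$ with zero multiplication.

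The strongest statement one could expect would replace (ii) by an ideal $I$ of $S$ with $|I|\le K^{O(1)}|A|$ and $S/I$ nilpotent. Theorem \ref{tf} proves this for torsion-free rings, but we have not proved it in general. Theorem \ref{main} loses a factor $|A|^\delta$ and does not bound $N$. In the presence of torsion it therefore complements the theorems of \cite{tao}, \cite{bourgain} and \cite{km}, and does not contain them.

We find $S$ by minimising an entropy functional, in the spirit of Gowers, Green, Manners and Tao \cite{ggmt}. A version of Tao's self-improving property \cite[Section 3]{tao} then gives approximate invariance under integer dilations in each semisimple quotient. A polynomial argument turns this invariance into density.

\subsection{Organisation of the paper}

Section \ref{sumset} contains the additive tools. Section \ref{key} constructs $S$, Section \ref{proofs} proves the two theorems, and Section \ref{special} records some special cases. Implied constants are absolute unless subscripted.

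\section{Sum set estimates}\label{sumset}

\subsection{Entropy}

Random variables take finitely many values. We write $\HH$ for entropy, $\I$ for mutual information, and $X/E$ for the image of $X$ modulo a subgroup $E$.

A \emph{labelled} random variable is a random variable $g$ together with a second one, its label. The symbols $g',g_1,g_2,\dots$ denote independent copies, each with its own label. \emph{All entropies and informations are conditioned on the labels involved.} If a subgroup $E$ or a map $\phi$ is random, then $\E\HH(g/E)$ and $\E\HH(\phi g)$ are computed for each fixed $E$ or $\phi$ and then averaged.

For independent $X,Y,Z$ in an abelian group, a subgroup $E$ and an endomorphism $a$, we have
\begin{align}
\HH(X+Y+Z)-\HH(X+Y)&\le\HH(X+Z)-\HH(X),\label{kv}\\
\HH((X+Y)/E)+\HH(X+Y\mid X/E,Y/E)&\le\HH(X+Y),\label{fib}\\
\HH(X+aZ)-\HH(X+aY)&\le\HH(Y+Z)-\HH(Y).\label{tri}
\end{align}
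The first is the Kaimanovich--Vershik inequality \cite{kv}, and the second follows from the chain rule. The third follows from the first and $\I(Z:a(Y+Z))\le\I(Z:Y+Z)$.

Put $\ell_g(a):=\HH(g+ag')-\HH(g)=\I(g':g+ag')$. Then
\begin{equation}\label{sub}
\ell_g(ab)\le\ell_g(a)+\ell_g(b),\qquad \ell_g(a+b)\le\ell_g(a)+\ell_g(b)+\ell_g(1).
\end{equation}
The first bound is \eqref{tri}. The second holds because $\I(g':g_1+ag'+g_2+bg')\le\ell_g(a)+\ell_g(b)$.

We call $g$ \emph{$\eta$-robust} if $\ell_{g/E}(1)\le\eta\HH(g/E)$ for every subgroup $E$. This property passes to homomorphic images.

Our first lemma is a Harder--Narasimhan filtration. Its last assertion is a discrete Brascamp--Lieb inequality (compare \cite{bcct}).

\begin{lemma}[Slope filtration]\label{slope}
Let $g$ be a labelled variable in a finite abelian group $G$, and let $h(E):=\HH(g\mid g/E)$. There are subgroups $E_\mu$ maximising $h(E)-\mu\log|E|$ such that, for all homomorphisms $\phi_1,\dots,\phi_m$ from $G$ to an abelian group,
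$$\HH(g)=\int_0^1\log|E_\mu|\,d\mu,\qquad \HH\Big(\sum_t\phi_tg_t\Big)\ge\int_0^1\log\Big|\sum_t\phi_tE_\mu\Big|\,d\mu.$$
In particular, if a random homomorphism $\phi$ has $\E\log|\phi E|\ge\alpha\log|E|$ for all $E$, then $\E\HH(\phi g)\ge\alpha\HH(g)$.
\end{lemma}

\begin{proof}
The function $h$ is supermodular and $\log|E|$ is modular. So there is a largest maximiser $E_\mu$, which decreases with $\mu$ and vanishes for $\mu>1$. Let $G=E^0\supset\dots\supset E^r=0$ be its values. Both $E^{j-1}$ and $E^j$ are maximisers at the transition point $\mu_j$. For any subgroup $M$,
\begin{align*}
h(M\cap E^{j-1})-h(M\cap E^j)&\le h(E^j+M\cap E^{j-1})-h(E^j)\\
&\le\mu_j\log[M\cap E^{j-1}:M\cap E^j].
\end{align*}
Summing gives $h(M)\le\int\log|M\cap E_\mu|\,d\mu$, with equality for $M=G$. Taking $M=\ker\phi_1$ proves the case $m=1$. By the chain rule, the $m$-th Cartesian power of a maximiser for $g$ is a maximiser for $(g_1,\dots,g_m)$. So the same calculation applies in $G^m$.
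\end{proof}

\subsection{Gauges}

A \emph{gauge system} on a finite abelian group $G$ consists of a set of states. Each state $\kappa$ has a subadditive function $\|\cdot\|_\kappa:G\to[0,\infty)$ vanishing at $0$. We write $N_\kappa$ for the subgroup on which it vanishes, and require the non-zero values to be bounded below uniformly in $\kappa$. For each $b\in G$ there is a \emph{move} $\kappa\mapsto\kappa[b]$, of \emph{price} $\|b\|_\kappa$, and we require
\begin{equation}\label{exch}
\|x\|_{\kappa[b]}+\|x\|_{\kappa[x+b]}\le\|x\|_\kappa\qquad(x,b\in G).
\end{equation}
We need two examples.

\emph{Ranks.} A \emph{corner} for linear maps $V\to V'$ is a pair $\kappa=(X,Y)$ of subspaces $X\subset V$, $Y\subset V'$. Its size is $|\kappa|:=\dim V/X+\dim Y$. A map $x$ induces $x_\kappa:X\to V'/Y$, and $\kappa$ \emph{kills} $x$ if $x_\kappa=0$. Set
$$\|x\|_\kappa:=\rk x_\kappa,\qquad \kappa[b]:=(X\cap b^{-1}Y,\ Y+bX).$$
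A move increases the size by twice its price. The inclusion $x_\kappa(\ker b_\kappa)\subset\operatorname{im}(x+b)_\kappa$ gives \eqref{exch}.

\emph{Degrees.} Here the states are non-zero homogeneous polynomials $f$. Let $\|v\|_f$ be the degree of $f(x+tv)$ in $t$, with $x$ a vector of indeterminates, and let $f[v]$ be the leading coefficient. A move lowers $\deg f$ by its price. To check \eqref{exch}, consider the $\|v\|_f$ roots $s$ of $f(x+sv+tb)$, with an extension of the valuation at $t=\infty$. By Gauss's lemma, exactly $\|v\|_{f[b]}$ roots have $s$ integral, and exactly $\|v\|_{f[v+b]}$ have $s-t$ integral. No root has both properties.

\begin{lemma}[Gauge lemma]\label{gauge}
Let $g$ be a labelled variable in $G$ and $\zeta$ a random variable, with $\ell_g(1),\I(g:\zeta)\le D$ for some $D>0$. Let $a\in G$ and a state $\kappa_0$ be determined by $\zeta$ and the label. Then there is a random finite sequence of moves from $\kappa_0$, of expected total price $O(\E\|g-a\|_{\kappa_0})$, whose final state $\kappa$ satisfies $\E\HH(g/N_\kappa)=O(D)$.
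\end{lemma}

\begin{proof}
We first condition $g$ so that long sums reveal little about it. (Slow growth of iterated sums is also obtained by entropy methods in \cite{rag}.) Let $s_n$ be a sum of $n$ fresh copies of $g$, and set $F(n):=\HH(s_n)$. By \eqref{kv}, $F'(n):=F(n+1)-F(n)$ is non-increasing and at most $D$.

Fix a large $J$. Among variables $Z$ that determine $\zeta$, choose $Z_0$ minimising $\HH(g+s_1\mid Z)-\frac12\HH(g\mid Z)$ to within $D/J$. Comparison with $\zeta$ gives $\I(g:Z_0)\le5D$. Comparison with $(Z_0,Y)$ gives
\begin{equation}\label{sdpi}
\I(g+u:Y\mid Z_0)\le\tfrac12\I(g:Y\mid Z_0)+D/J
\end{equation}
for any $Y$, where $u$ is a fresh copy of $g$.

Put $q(n):=\HH(g+s_n\mid Z_0)-F(n)$, and let $s,s'$ be independent copies of $s_n$. Conditioning on $Z_0$ throughout, and using \eqref{sdpi} with $Y=(g+s,s+s')$, we get
\begin{align*}
&q(2n+1)+F(2n+1)-F(n+1)=\I(g+u+s+s':g+s)\\
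&\qquad\le\I(s+s':g+s)+\I(g+u:g+s\mid s+s')\\
&\qquad\le\tfrac12\I(s+s':g+s)+\tfrac12\I\big((g,s+s'):g+s\big)+D/J\\
&\qquad\le\tfrac12q(n)+F(2n)-F(n)+D/J.
\end{align*}
The last line uses $\I(s+s':s)=F(2n)-F(n)$. Thus
$$q(2n+1)\le\tfrac12q(n)+F'(n)-F'(2n+1)+D/J.$$
Telescoping gives $\sum_{i=1}^Jq(2^i-1)=O(D)$.

Write $x=g-a$. We construct $Z_j$, and states $\kappa_j$ determined by $Z_j$ and the label, for $j\le J$. Given $Z_j$ and the label, let $b,b'$ be independent sums of $m_j:=\lceil2^{j/2}\rceil$ conditionally independent copies of $x$. Set $Z_{j+1}:=(Z_j,x+b,b')$. By \eqref{exch}, one of the two choices $\kappa_{j+1}=\kappa_j[b']$ and $\kappa_{j+1}=\kappa_j[x+b]$ gives $\E\|x\|_{\kappa_{j+1}}\le\frac12\E\|x\|_{\kappa_j}$. The expected total price is at most $\sum_j(m_j+1)2^{-j}\E\|x\|_{\kappa_0}$, as required.

Let $\iota_j:=\I(g:Z_j)$. Two uses of \eqref{kv} give, for every $n$,
\begin{align*}
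\iota_{j+1}-\iota_j&=\HH(x+b\mid Z_j)-\HH(b\mid Z_j)
\le\frac{\HH(x+b\mid Z_j)-\HH(x\mid Z_j)}{m_j}\\
&\le\frac{F(n)+(m_j+1)q(n)-\HH(g)+\iota_j}{m_j}\le\frac{nD+\iota_j}{m_j}+2q(n).
\end{align*}
Taking $n=2^{\lfloor j/4\rfloor+1}-1$ yields $\iota_J=O(D)$.

For $\kappa=\kappa_J$, inequality \eqref{fib} gives
$$\HH(g)+D\ge\HH(g+g'\mid Z_J)\ge\E\HH(g'/N_\kappa)+\HH(g\mid Z_J)-\HH(x/N_\kappa\mid Z_J).$$
The probability that $x\notin N_\kappa$ tends to $0$ as $J\to\infty$, so the last entropy is at most $D$ for large $J$. The lemma follows.
\end{proof}

\subsection{Dilations}

The next lemma is uniform in $p$. For small $p$ we use \cite[Theorem 1.3]{ggmt}. With $\mathrm d[X;Y]:=\HH(X-Y)-\frac12\HH(X)-\frac12\HH(Y)$ computed on independent copies, it says that for $X$ in an $\F_p$-vector space there is a subspace $E$ whose uniform distribution satisfies $\mathrm d[X;U_E]=O(p^3\mathrm d[X;X])$. For large $p$ we adapt the method of multiplicities from the Kakeya problem \cite{dkss}, \cite{bc}.

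\begin{lemma}[Dilation invariance implies density]\label{dil}
Let $0<\theta<1/10$. Let $g$ be a labelled variable in a finite $\F_p$-vector space $G$, with $\ell_g(\lambda)\le D$ for all $\lambda\in\F_p$. Then there is a subspace $E$ with
$$\HH(g/E)=O_\theta(D),\qquad(1-4\theta)\log|E|\le\HH(g)+O_\theta(D).$$
\end{lemma}

\begin{proof}
We may assume $D>0$. Suppose first that $p=O_\theta(1)$. For some value of the label, the conditioned variable has average distance at most $D$ from the others. The quoted theorem and the Ruzsa triangle inequality give $E$ with
$$\HH(g/E)+\tfrac12\log|E|-\tfrac12\HH(g)=O_\theta(D).$$
This suffices, since $\HH(g)\le\HH(g/E)+\log|E|$.

Now let $p$ be large, and let $C_0$ be the constant in the conclusion of Lemma \ref{gauge}. Let $E$ have least dimension $n$ subject to $\HH(g/E)\le C_0D/\theta$; we may assume $n\ge1$. A generic $\F_p$-linear map $\phi:G\to\overline{\F}_p^{\,n}$ sends every $n$-dimensional subspace to a spanning set. With $\lambda$ uniform in $\F_p$, put
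$$s:=(\lambda,\phi(g'+\lambda g)),\qquad v:=(1,\phi g).$$
Then $\HH(s)\le\log p+\HH(g)+D$.

Let $P(s)$ be the probability of $s$ given the two labels. For large $\rho$, counting coefficients gives a non-zero polynomial $f$ of degree at most $\rho$, depending on the labels, with
$$\mult_sf\ge\tfrac12\rho P(s)^{1/(n+1)}\quad\text{for all }s.$$
Let $\nu$ be the order of vanishing of $f$ along the line through $s$ in direction $v$. This line does not depend on $\lambda$. Some Hasse derivative of order $\nu$ is non-zero on the line, and counting its zeros gives $\E(\mult_sf-\nu)\le\rho/p$.

Let $f_s$ be the lowest homogeneous part of $f$ at $s$. Each of its monomials has degree at least $\nu$ in coordinates transverse to the line, so $\|v\|_{f_s}\le\mult_sf-\nu$. Apply Lemma \ref{gauge} to $(1,g)\in\F_p\times G$, with the degree gauges pulled back through $\phi$. We take $a=0$ and $\kappa_0=f_s$, and let $\zeta$ consist of $\lambda$, $g'+\lambda g$ and the label of $g'$. The expected price is $O(\rho/p)$.

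By Markov's inequality and the minimality of $n$, with probability at least $1-\theta$ the space $N_\kappa\cap(0\times G)$ has dimension at least $n$. On this event the final polynomial depends on the first coordinate only, so its degree is at most $\|v\|_{f_s}$. Hence $\mult_sf$ is at most $\|v\|_{f_s}$ plus the price. Jensen's inequality on this event gives
$$(1-\theta)\exp\Big(-\frac{\HH(s)}{(1-\theta)(n+1)}\Big)=O(1/p).$$
For large $p$ we conclude that $\HH(s)\ge(1-\theta)^2(n+1)\log p$. Therefore $\HH(g)+D\ge(1-4\theta)n\log p$.
\end{proof}

\subsection{Matrices of low rank}

Let $V_1,V_2,V_3$ be finite $\F_p$-vector spaces. Subspaces $R_i\subset V_i$ \emph{cover} $T\in V_1\otimes V_2\otimes V_3$ if $T$ vanishes in $\bigotimes_iV_i/R_i$. The following is a case of the tensor product theorem for filtered spaces \cite{fw}, \cite{totaro}. We include a proof by Kempf's method \cite{kempf}.

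\begin{lemma}[Rounding]\label{round}
Suppose that random subspaces $R_i$ always cover $T$. Let $U_i\subset V_i$ maximise $\E\dim(U\cap R_i)-\frac14\dim U$. Then the $U_i$ cover $T$.
\end{lemma}

\begin{proof}
After dividing by the $U_i$, we have $\E\dim(U\cap R_i)\le\frac14\dim U$ for all $U$, and must show $T=0$. Suppose not. Consider bases of the $V_i$ with real weights, such that each basis tensor occurring in $T$ has total weight at least $1$. Choose bases and weights $\alpha$ of least Euclidean norm. Then $\alpha\ge0$ and $\alpha\ne0$.

The constraint depends only on the spans $V_i^t$ of the vectors of weight at least $t$. So, given the $R_i$, we may take the bases adapted to the $R_i$ as well. Let $\beta$ equal $3$ on basis vectors in $R_i$ and $-1$ on the others. Then $\beta$ also satisfies the constraint, and convexity gives
$$0<\alpha\cdot\alpha\le\alpha\cdot\beta=\sum_i\int_0^\infty\big(4\dim(V_i^t\cap R_i)-\dim V_i^t\big)\,dt.$$
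The right side has non-positive mean, a contradiction.
\end{proof}

We can now extend Flanders' description \cite{flanders} of linear spaces of low rank matrices to robust variables.

\begin{lemma}[Robust matrices]\label{low}
There is an absolute $\eta_0>0$ with the following property. Let $g$ be an $\eta_0$-robust labelled linear map between finite $\F_p$-vector spaces, which can take the value $0$ for every label. Then one corner of size $O(\E\rk g)$ kills every value of $g$.
\end{lemma}

\begin{proof}
It suffices to find such a corner with $\HH(g_\kappa)=0$. Let $L$ be a large constant. Call $g$ \emph{spread} if $\E(\rk g-\rk g_\kappa)\le|\kappa|/L$ for all $\kappa$. Suppose that $g$ is spread and $\HH(g)>0$. Fix $\kappa=(X,Y)$, and put $D:=\HH(g_\kappa)+\eta_0\HH(g)$.

Apply Lemma \ref{gauge} with $\zeta=g_\kappa$, $a=0$ and $\kappa_0=(\ker g_\kappa,0)$. Here $\|g\|_{\kappa_0}=\rk(g|_X)-\rk g_\kappa$ has mean at most $|\kappa|/L$. We get a random corner $(X_1,Y_1)$, killing a space $M_1$ of maps, with
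$$\E\big(\dim(\ker g_\kappa/X_1)+\dim Y_1\big)=O(|\kappa|/L),\qquad\E\HH(g/M_1)=O(D).$$

The triple $(M_1^\perp,X_1^\perp,Y_1)$ covers the tensor that evaluates a map at a vector of $X$. Lemma \ref{round} gives a fixed cover $(M_2^\perp,X_2^\perp,Y_2)$, so $(X_2,Y_2)$ kills $M_2$. By the maximality in that lemma, $\dim Y_2\le4\E\dim Y_1$, and
\begin{align*}
\dim X/X_2&\le4\E\dim X/(X_1+X_2)\\
&\le4\E\big(\rk(g|_X)-\rk(g|_{X_2})\big)+O(|\kappa|/L).
\end{align*}
The last expectation is at most $(|\kappa|+\dim X/X_2)/L$. Hence $\dim X/X_2+\dim Y_2=O(|\kappa|/L)$.

Maximality also gives $\E\dim(M+M_1)/(M_2+M_1)\ge\frac14\dim M/M_2$ for every $M\supset M_2$. So $\HH(g/M_2)\le4\E\HH(g/M_1)=O(D)$ by Lemma \ref{slope}.

Now apply the transposed argument to $(X_2,Y_2)$. This gives a corner of size $O(|\kappa|/L)$ in which $g$ has entropy $O(D)$. Thus, for a suitable absolute $n$ and $\eta_0=2^{-n}$:
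\begin{itemize}
\item[$(*)$] If $g$ is spread and $\HH(g_\kappa)\le2^{-n}\HH(g)$, then some corner of size $O(|\kappa|/L)$ at least halves the entropy of $g$.
\end{itemize}

For general $g$, we repeatedly replace $g$ by some $g_\kappa$, alternating two kinds of step until the entropy is zero. In the first kind, $\kappa$ maximises $L\,\E(\rk g-\rk g_\kappa)-|\kappa|$. The result is spread, and these steps have total size at most $L\,\E\rk g$. In the second kind, $\kappa$ is a smallest corner that at least halves the entropy. The process stops because there are finitely many corners.

By $(*)$, a step of the second kind has size $O(1/L)$ times the total size of the at most $2n$ steps beginning with it. For large $L$, these steps therefore account for at most half of the total size. The composite corner has size at most $2L\,\E\rk g$.
\end{proof}

\section{The key proposition}\label{key}

Let $A,R,K$ be as in Theorem \ref{main}. Pl\"unnecke's inequality \cite{tv}, applied to $A$ and $A\cup A\cdot A$, gives
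$$|A+A+A\cdot A+A\cdot A|\le(2K)^4|A|.$$

For a subgroup $V$, let $x$ be uniform on $A$ and let $\tilde x$ be uniform on $A\cap(x+V)$. Define $y_V:=x-\tilde x$, labelled by $\tilde x$. It can take the value $0$ for every label. Call $V$ \emph{spanned} if it is generated by $V\cap(A-A)$, which is the set of values of $y_V$.

A random element of a subgroup $W$ is \emph{admissible} if it equals $b-\tilde b$, where $b,\tilde b$ are each uniform on $A$, with any joint distribution. For example, $y_V$ is admissible when $V\subset W$.

\begin{proposition}[Construction of the subring]\label{basic}
Let $\eps>0$ be sufficiently small. There is a spanned subgroup $W$ such that $S:=\langle W\rangle$ and $y:=y_W$ have the following properties.
\begin{itemize}
\item[(i)] (Covering) $A$ meets at most $K^{O(1/\eps^2)}$ cosets of $W$.
\item[(ii)] (Additive structure) $y$ is $2\eps$-robust.
\item[(iii)] (Multiplicative structure) If $J$ is an ideal of $S$ and $z\in W$ is admissible, then left and right multiplication by $z$ satisfy
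$$\E\ell_{y/J}(z\cdot),\ \E\ell_{y/J}(\cdot z)\le3\eps\HH(y/J).$$
\item[(iv)] (Closure) $S=W+WW$.
\item[(v)] (Expansion) If $\Xi$ is a subspace of $\operatorname{Hom}(S/W,\F_p)$, then the functionals $u\mapsto\xi(uw)$ on $W$, for $\xi\in\Xi$ and $w\in W$, span a space of dimension at least $2\dim\Xi$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Choice of $W$.} Let $x_0,\dots,x_3,b_1,b_2$ be independent and uniform on $A$, and treat $b_1,b_2$ as labels. Put $T_0:=x_0+x_1b_1+b_2x_2$ and $T:=T_0+x_3$. Define
\begin{gather*}
c(V):=\HH(x_0/V),\qquad f_1(V):=\HH(x_0+x_1\mid x_1/V),\\
f_2(V):=\HH(T_0\mid x_1/V,x_2/V),\\
\Phi(V):=\HH(T\mid T/\langle V\rangle)+(1+\eps)c(V)+\eps^{-1}(f_1(V)+f_2(V)).
\end{gather*}
For $V'\subset V$ we have $c(V')-c(V)=\HH(y_V/V')$.

The function $\Phi$ takes finitely many values, and does not increase when $V$ is replaced by the group generated by $V\cap(A-A)$. So it has a spanned minimiser $W$. The same remark applies to the later optimisations. We have
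\begin{align*}
(1+2/\eps)\log|A|+\eps c(W)&\le\Phi(W)\le\Phi(R)\\
&\le(1+2/\eps)(\log|A|+O(\log K)).
\end{align*}
Thus $c(W)=O(\eps^{-2}\log K)$. Some coset of $W$ contains $e^{-c(W)}|A|$ or more points of $A$, and (i) follows from $|A+A|\le K|A|$.

Write $\Delta(M):=\HH(T/M\mid T/S)$ for subgroups $M\subset S$. For $V\subset W$, minimality gives
\begin{equation}\label{stable}
\Delta(\langle V\rangle)\le(1+\eps)\HH(y/V),\qquad f_i(W)-f_i(V)\le2\eps\HH(y/V).
\end{equation}
For any $V'\subset V$, data processing gives
\begin{equation}\label{rob}
\ell_{y_V/V'}(1)\le\I(x_1/V':x_0+x_1\mid x_1/V)=f_1(V)-f_1(V').
\end{equation}
This proves (ii).

\emph{Products.} Let $V\subset W$ and $M\subset S$ be subgroups with $\langle V\rangle\subset M$. Let $z\in W$ be admissible, with $Vz\subset M$ always. We claim that
\begin{equation}\label{prod}
\E\HH((y+y'z)/M)\le\HH(y/M)+3\eps\HH(y/V).
\end{equation}
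Put $S'=\langle V\rangle$. Conditioning on $T_0$ and $x_3/(W\cap M)$ shows that
$$\Delta(S')-\Delta(M)\ge\HH(y/S')-\HH(y/M).$$
Since $W\cap S'$ generates $S'$, \eqref{stable} now gives $\Delta(M)\le\HH(y/M)+\eps\HH(y/V)$.

For a lower bound, realise $z$ as $b_1-\tilde b_1$. Then $\tilde T_0:=T_0-x_1z$ is $T_0$ with $\tilde b_1$ in place of $b_1$. Let $Z$ consist of $b_1,\tilde b_1,b_2$ and the $x_i/W$ for $i=1,2,3$. The pair $(Z,\tilde T_0)$ determines $T/S$, and $(Z,x_1/V)$ determines $x_1z/M$. Hence
\begin{align*}
\Delta(M)&\ge\HH((x_3+x_1z)/M\mid Z,\tilde T_0)\\
&\ge\E\HH((y+y'z)/M)-\I(\tilde T_0:x_1/V\mid Z).
\end{align*}
The last information is at most $f_2(W)-f_2(V)$, which proves \eqref{prod}. The version with $z$ on the left is proved using $b_2x_2$. Taking $M=J$ and $V=W\cap J$ gives (iii).

\emph{Flat subgroups.} Let $\eta\le\eta_0$ be a small absolute constant. Fix a spanned $V\subset W$ with $y_V$ $\eta$-robust, and let $z$ be distributed as $y_V$. For spanned $B,L$, call $B$ \emph{right-flat over $L$} if
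$$\E\HH\big(y_Bz/(L+B'V)\big)\le\eta\HH(y_B/B')\quad\text{for all }B'\subset B.$$
Left-flatness is defined by reversing the products.

Let $B$ be right-flat over $L$, and let $\Xi$ be a subspace of $\operatorname{Hom}((L+BV)/L,\F_p)$. Write $\xi v$ for the functional $u\mapsto\xi(uv)$ on $B$, and $\Xi V$ for the span of these. We claim that
\begin{equation}\label{expand}
\dim\Xi V\ge2\dim\Xi.
\end{equation}
Otherwise choose $\Xi\ne0$ minimising $t:=\dim\Xi V/\dim\Xi<2$, and put $Q:=\Xi V\ne0$. For a subspace $U\subset Q$, the elements of $V$ act as maps $\Xi\to Q/U$. A corner $(\Xi_0,Y)$ killing them all has size at least
$$\dim\Xi/\Xi_0+\dim(\Xi_0V+U)/U\ge\tfrac12(t\dim\Xi-\dim U)=\tfrac12\dim Q/U.$$
By Lemma \ref{low}, $\E\dim(\Xi z+U)/U\gg\dim Q/U$.

Let $B'$ be the common kernel of $Q$, so that $B/B'=Q^*$. By Lemma \ref{slope}, the restriction of $y_B/B'$ to $\Xi z$ has mean entropy $\gg\HH(y_B/B')>0$. This restriction is determined by $y_Bz/(L+B'V)$. For small $\eta$ this contradicts flatness, and \eqref{expand} follows.

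Next, if $B_1$ is right-flat over $L_1$ and $B_2$ is left-flat over $L_2$, then
\begin{equation}\label{triple}
B_1VB_2\subset L_1B_2+B_1L_2.
\end{equation}
Suppose not. These groups are finitely generated, so for some $p$ there is a homomorphism $\xi$ from their sum onto $\F_p$ which kills the right side. Let $n_i>0$ be the dimension of $B_i$ modulo the kernel of the trilinear form $\xi(u_1vu_2)$. Applying \eqref{expand} to the functionals $\xi(\,\cdot\,u_2)$, $u_2\in B_2$, gives $n_1\ge2n_2$. By symmetry $n_2\ge2n_1$, which is absurd.

For spanned $L\subset V$, let $L^*$ be a spanned subgroup $B\subset L$ maximising
\begin{equation}\label{psi}
\E\HH\big(y_Lz/(L+BV)\big)+\E\HH\big(zy_L/(L+VB)\big)-\eta\HH(y_L/B).
\end{equation}
The maximum is non-negative, as the choice $B=L$ shows. On passing from $B$ to $B'\subset B$, the first term increases by at least $\E\HH(y_Bz/(L+B'V))$, by the chain rule. The second behaves in the same way. So $L^*$ is both right-flat and left-flat over $L$.

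Put $B=V^*$ and $C=B^*$. Then \eqref{triple} gives
$$BVB\subset VB+BV,\quad BVC\subset VC+BB,\quad CVB\subset BB+CV.$$
For $G:=V+BV+VB$, it follows that $CGC\subset BVB\subset G$. As $G$ contains $C$ and $CC$, we conclude that
\begin{equation}\label{close}
\langle V^{**}\rangle\subset V+VV.
\end{equation}

\emph{Closure.} We show that this construction does not shrink $W$. Set $V_0:=W$. Given $V_j$, perform the construction with $V=V_j$, and let $V_{j+1}$ be a spanned subgroup of $V_j^{**}$ minimising $f_1+\eta c$. By \eqref{rob}, $y_{V_{j+1}}$ is again $\eta$-robust. The numbers $c_j:=\HH(y/V_j)$ are non-decreasing and bounded, and $c_0=0$.

Let $L$ be $V_j$ or $V_j^*$. Both $L+L^*V_j$ and $L+V_jL^*$ contain $V_{j+1}+V_{j+1}V_{j+1}$, and hence contain $\langle V_{j+2}\rangle$ by \eqref{close}. Apply \eqref{prod}, with the subgroup $V_{j+2}$, to bound the first two terms of \eqref{psi}. This gives
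$$\eta\big(\HH(y/L^*)-\HH(y/L)\big)\le2\HH(y/L)+6\eps c_{j+2}.$$
The choice of $V_{j+1}$ and \eqref{stable} give $\eta(c_{j+1}-\HH(y/V_j^{**}))\le2\eps c_{j+1}$. Together these yield
$$c_{j+1}\le C_1(c_j+\eps c_{j+2})$$
for an absolute $C_1\ge1$.

So $\sigma:=\sup_j(4C_1)^{-j}c_j$ satisfies $\sigma\le(\frac14+4C_1^2\eps)\sigma$, and therefore vanishes. Since $W$ is spanned, $W=V_1=W^{**}=W^*$. Now (iv) is \eqref{close} and (v) is \eqref{expand}.
\end{proof}

\section{Proofs of theorems}\label{proofs}

\subsection{Semisimple quotients}

Let $W,S,y$ be given by Proposition \ref{basic}. List the quotients of $S$ that are matrix rings over finite fields as $S_i=M_{n_i}(F_i)$, with distinct kernels. For a finite set $P$ of indices, $S$ maps onto $S_P:=\prod_{i\in P}S_i$. Write $x_P$ for the image of $x$, and set
$$H_P:=\HH(y_P),\qquad s_P:=\log|S_P|.$$
Note that $H_P>0$ if $P\ne\emptyset$. Let $\rk_ix\in[0,1]$ be the rank of $x$ in $S_i$, divided by $n_i$. For subgroups we use the metric $\dist(E,E'):=\log[E+E':E\cap E']$.

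We need the standard description of non-commutative rank \cite{fr}, \cite{dm}, \cite{iqs}. Let $\mathcal M$ be a space of matrices over $\F_p$, and let $\rho$ be the least size of a corner killing it. Then for all large $k$, the largest rank in $\mathcal M\otimes M_k(\overline{\F}_p)$ is $k\rho$.

\begin{lemma}[Almost invariant subgroups]\label{ideal}
Let $z$ be distributed as $y$. Every subgroup $E$ of $S_P$ is within distance $O(r(E))$ of an ideal, where
$$r(E):=\E\log[E+zE:E]+\E\log[E+Ez:E].$$
\end{lemma}

\begin{proof}
Everything splits over the primes, so assume that $S_P$ has characteristic $p$. Let $W_P$ be the image of $W$. Right multiplication by $W_P$ gives maps $W_P\to S_P/W_P$. By Proposition \ref{basic}(v), a corner killing them has size at least $\dim S_P/W_P$. So for large $k$, every element of $S_P\otimes M_k(\overline{\F}_p)$ has the form $w_0+w_1w_2$, with $w_i\in W_P\otimes M_k(\overline{\F}_p)$.

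Left multiplication gives maps $E\to S_P/E$. By Lemma \ref{low}, those coming from $W_P$ are killed by a corner of size $\rho=O(r(E)/\log p)$. Put $\tilde E=E\otimes\overline{\F}_p^{\,k}$. The quantity $\dim(\tilde E+x\tilde E)/\tilde E$ is at most $k\rho$ for $x=w_i$, and is subadditive under sums and products. It is therefore at most $3k\rho$ for every $x$.

Hence a corner $(X,Y)$ of size at most $3\rho$ kills all of $S_P$. The left ideal $S_PX$ is then within $O(r(E))$ of $E$. By symmetry, so is a right ideal.

Suppose these one-sided ideals occupy fractions $\alpha,\beta$ of the dimension of $S_i$. Their intersection then occupies the fraction $\alpha\beta$. Since $\alpha+\beta-2\alpha\beta\ge\min(\alpha,1-\alpha)$, rounding each $\alpha$ to $0$ or $1$ gives the required ideal.
\end{proof}

Let $u$ be a labelled variable in $S_P$, with slope filtration $E_\mu$. Lemmas \ref{slope} and \ref{ideal} give ideals $J_\mu$ with
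\begin{equation}\label{near}
\int_0^1\dist(E_\mu,J_\mu)\,d\mu\ll\int_0^1r(E_\mu)\,d\mu\le\E\ell_u(z\cdot)+\E\ell_u(\cdot z).
\end{equation}
For $u=y_P$ the right side is $O(\eps H_P)$. In this case define \emph{weights}, depending on $P$, by
$$w_i:=\log|S_i|\cdot\operatorname{meas}\{\mu:S_i\subset J_\mu\}.$$
Then $\sum_iw_i=(1+O(\eps))H_P$. For homomorphisms $\phi_t$ that are direct sums of maps on the $S_i$, Lemma \ref{slope} gives
\begin{equation}\label{weights}
\HH\Big(\sum_{t\le m}\phi_t(y_t)_P\Big)\ge\sum_iw_i\frac{\log|\sum_t\phi_tS_i|}{\log|S_i|}-O(m\eps H_P).
\end{equation}

\begin{lemma}[Rank bound]\label{rank}
There is an absolute $c_1\in(0,1)$ such that, for all $a,b\in S_P$ and any $\tilde y\in S$ jointly distributed with $y$,
$$\E\sum_iw_i\rk_i\big(a(y-\tilde y)b\big)\ge c_1\sum_iw_i\rk_i(a)\rk_i(b)-O\big(\eps H_P+\I(y:\tilde y)\big).$$
\end{lemma}

\begin{proof}
Take as states the tuples of corners over the fields $F_i$, with gauge $\sum_iw_i\rk(x_{\kappa_i})/n_i$. Start from $\kappa_i=(\operatorname{im}b_i,\ker a_i)$. When $w_i>0$, the relative codimension of $N_\kappa$ in $S_i$ is initially $\rk_i(a)\rk_i(b)$. A move lowers the weighted sum of these codimensions by at most twice its price.

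Apply Lemma \ref{gauge} to $y_P$, with $\zeta=\tilde y$ and shift $\tilde y_P$. By \eqref{weights},
$$\sum_iw_i\rk_i(a)\rk_i(b)-2\E(\text{price})\le O\big(\eps H_P+\I(y:\tilde y)\big).$$
The bound on the price now gives the claim.
\end{proof}

\begin{proposition}[Density]\label{dense}
Let $\theta>0$ be small, and let $\eps$ be small enough in terms of $\theta$. Then $H_P\ge(1-\theta)s_P$ for every finite $P$.
\end{proposition}

\begin{proof}
We induct on $|P|$, so assume that $P\ne\emptyset$ and that the claim holds for its proper subsets. Write $H=H_P$ and $\ell=\ell_{y_P}$. We choose a small absolute constant $c_0$, then $\theta$, $\tau$ and $\eps$, each small in terms of its predecessors.

\emph{A self-improving property.} We claim that for central $\lambda\in S_P$,
\begin{equation}\label{gap}
\ell(\lambda)\le c_0H\quad\Longrightarrow\quad\ell(\lambda)=O(\tau H).
\end{equation}
Let $(\tilde y,\tilde y')$ be a conditionally independent copy of $(y,y')$, given the labels and $y'_P+\lambda y_P$. Then $d:=y-\tilde y$ and $d':=\tilde y'-y'$ are admissible. Also $\lambda d_P=d'_P$ and $\I(y:\tilde y)\le\ell(\lambda)$.

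Let $P(\gamma):=\{i\in P:\E\rk_id<\gamma\}$ and $\gamma_0:=c_1/2$. Lemma \ref{rank} for $P(\gamma_0)$, with $a=b=1$, gives $H_{P(\gamma_0)}=O(\ell(\lambda))$. So $P(\gamma_0)\ne P$, and by induction
$$s_{P(\gamma_0)}=O(\ell(\lambda)),\qquad s_{P(\gamma_0)}\le H.$$

Define $m_j:=\lceil(c_1\gamma_j)^{-1}\log(1/\tau)\rceil$ and $\gamma_{j+1}:=\tau/m_j$. For some $j\le1/\tau$ we have $s_{P(\gamma_j)\setminus P(\gamma_{j+1})}\le\tau H$. Put $P':=P(\gamma_j)$, $P'':=P\setminus P'$ and $m:=m_j$; note that $m=O_\tau(1)$. Consider
$$\Sigma:=\sum_{t\le m}(y_td_tz_t)_P,$$
where the $d_t$ are independent copies of $d$ and the $z_t$ are independent copies of $y$. We add the $d_t$ and $z_t$ to the label.

For $t\le m$, write the left ideal $\sum_{k\le t}S_Pd_kz_k$ as $\{x:xb_t=0\}$. Then
$$\rk_ib_t-\rk_ib_{t+1}=\rk_i(d_{t+1}z_{t+1}b_t).$$
Using the weights of $P''$, set $\beta_t:=\E\sum_{i\in P''}w_i\rk_ib_t$. Lemma \ref{rank}, with $\tilde y=0$, gives $\beta_{t+1}\le(1-c_1\gamma_j)\beta_t+O(\eps H)$. Thus $\beta_m=O(\tau H)$. By \eqref{weights}, $\sigma:=\Sigma_{P''}$ has
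$$\HH(\sigma)\ge H_{P''}-O(\tau H).$$
On $P'$, the size of the same left ideal gives $\HH(\Sigma_{P'})\le\tau H+m\gamma_{j+1}H=2\tau H$.

Since $\lambda$ is central, $\lambda\Sigma$ has the same form as $\Sigma$, with $d'$ in place of $d$. By Proposition \ref{basic}(iii), \eqref{kv} and \eqref{sub},
\begin{equation}\label{absorb}
\HH(y_P+\Sigma),\ \HH(y_P+\lambda\Sigma)\le H+6m\eps H.
\end{equation}
Viewing $\sigma$ as an element of $S_P$, we get
$$H_{P'}+\HH(\sigma)\le\HH(y_P+\sigma)\le H+O(\tau H).$$
Hence $H_{P'}+H_{P''}\le H+O(\tau H)$.

The bounds \eqref{absorb} also hold in the quotient $S_{P''}$, with $H_{P''}$ in place of $H$. So \eqref{tri} with $Y=\sigma$ gives $\HH(y_{P''}+\lambda y'_{P''})\le H_{P''}+O(\tau H)$. Therefore
$$\ell(\lambda)\le s_{P'}+H_{P''}-H+O(\tau H)\le s_{P'}-H_{P'}+O(\tau H).$$
By induction, $s_{P'}-H_{P'}\le\theta s_{P'}=O(\theta\ell(\lambda))$. This proves \eqref{gap}.

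\emph{Integer dilations.} We have $\ell(1)\le2\eps H$. By \eqref{sub}, \eqref{gap} and induction on $\lambda$, every positive integer $\lambda$ has $\ell(\lambda)=O(\tau H)$.

Let $u_p$ be the component of $y_P$ in characteristic $p$, with the components of smaller characteristic added to its label. Then $\sum_p\HH(u_p)=H$. With $z$ distributed as $y$, put
$$D_p:=\max_{\lambda\in\F_p}\ell_{u_p}(\lambda)+\E\ell_{u_p}(z\cdot)+\E\ell_{u_p}(\cdot z).$$
By \eqref{fib} and the Chinese remainder theorem, $\sum_pD_p=O(\tau H)$.

Apply Lemma \ref{dil} to $u_p$ with parameter $\theta^2$. We obtain a subspace $E$ with
$$\HH(u_p/E)\le e_p,\qquad\log|E|\le\HH(u_p)+e_p,$$
where $D_p\le e_p=O(\theta^2\HH(u_p))+O_\theta(D_p)$. Thus $\sum_pe_p=O(\theta^2H)$.

By \eqref{near} for $u_p$, some $\mu\in[\frac13,\frac12]$ has $\dist(E_\mu,J_\mu)=O(D_p)$. Comparing $E_\mu$ with $E$ gives
$$h(E_\mu)-\mu\log|E_\mu|\ge(1-\mu)\HH(u_p)-2e_p.$$
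Since $h(E_\mu)\le\min(\HH(u_p),\log|E_\mu|)$, it follows that
$$\HH(u_p/J_\mu)=O(e_p),\qquad\log|J_\mu|\le\HH(u_p)+O(e_p).$$
Let $Q\subset P$ index the simple factors lying outside the ideals so chosen. Summing over $p$, we get
\begin{equation}\label{last}
s_{P\setminus Q}\le H+O(\theta^2H),\qquad H-H_{P\setminus Q}=O(\theta^2H).
\end{equation}

\emph{The remaining factors.} We claim that $H_Q=O(\theta^2H)$. If only one prime occurs, this is the bound on $\HH(u_p/J_\mu)$.

Suppose that several primes occur. By \eqref{fib}, the central idempotent $1_B$ of any $B\subset P$ satisfies
$$\ell(1_B)\ge H_B+H_{P\setminus B}-H.$$
First let $B$ consist of the factors of one characteristic. Then $1_B$ is an integer, so induction gives $H\ge(1-\theta)s_P-O(\tau H)$. Consequently every $\lambda$ has $\ell(\lambda)\le s_P-H\le c_0H$. Thus \eqref{gap} applies to $1_Q$, and the claim follows from \eqref{last}.

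In particular $Q\ne P$, so $s_Q=O(\theta^2H)$ by induction. With \eqref{last} this gives $s_P\le(1+O(\theta^2))H$, which closes the induction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Choose a small $\theta$ with $(1-\theta)^{-1}\le1+\delta$. Part (i) is Proposition \ref{basic}(i).

Since $H_P\le\log|A|$, Proposition \ref{dense} shows that there are only finitely many $S_i$. Let $P$ index them all, and let $N$ be the kernel of $S\to S_P$. Given the label $a$, the variable $y$ takes values in $(A-a)\cap S$. So $H_P\le\log|A'|$ for some $a$, which gives (ii).

It remains to see that $N$ is nilpotent. By Proposition \ref{basic}(iv), $(S,+)$ is generated by finitely many elements, say $r$. For each $m\ge1$, the image of $N$ in the finite ring $S/mS$ lies in the Jacobson radical, and so is nilpotent. In particular $N^{r+1}\subset pS$ for every prime $p$. Hence $N^{r+1}$ lies in the torsion subgroup of $S$. Let $m$ be the order of that subgroup. A high power of $N$ also lies in the torsion-free group $mS$, and so vanishes. \qed

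\subsection{Proof of Theorem \ref{tf}}

Take $\delta=1$ above. Multiplication by the integer $|S/N|$ maps $S$ into $N$. As $S$ is torsion-free, it is nilpotent. If its rank is $r$, then $S^{r+1}=0$.

To bound $r$ we reduce modulo $2$, as in \cite{gmt}. Doubling is injective on $W$, so \eqref{fib} and \eqref{sub} give
$$\HH(y/2W)\le\ell_y(2)\le3\ell_y(1)\le3\log K.$$
Let $g$ be a homomorphic image of $y/2W$. It is $2\eps$-robust, so Lemma \ref{dil} gives a subspace $E$ with $\log|E|=O(\HH(g))$ and $\HH(g/E)\le\frac12\HH(g)$. Iterate this until the entropy vanishes. Since $W$ is spanned, we obtain $\dim W/2W=O(\log K)$. By Proposition \ref{basic}(v) with $p=2$, the rank of $S/W$ is at most half the rank of $W$. Thus $r=O(\log K)$. \qed

\section{Special cases}\label{special}

\subsection{Finite semisimple rings}

The next result applies to $M_n(\F_q)$ with an exponent independent of both $n$ and $q$. It also applies to $\Z/q\Z$ for square-free $q$.

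\begin{theorem}[Uniform sum-product estimate]
For each $\delta>0$ there is $c>0$ with the following property. Let $R$ be a non-zero finite semisimple ring, and let $A\subset R$ satisfy $1\le|A|\le|R|^{1-\delta}$. If $A$ meets at least $M$ cosets of every proper subring of $R$, then
$$|A+A|+|A+A\cdot A|\ge M^c|A|.$$
\end{theorem}

\begin{proof}
Let $K|A|$ be the left side, and apply Theorem \ref{main}. If $S=R$, then $N=0$ and $|R|\le|A|^{1+\delta}<|R|$, which is impossible. So $S$ is proper, and $M\le K^{C_\delta}$.
\end{proof}

\subsection{Reduced rings}

If $R$ has no non-zero nilpotent element, then $N=0$ in Theorem \ref{main}. So $A$ is covered by $K^{C_\delta}$ cosets of a subring of size at most $|A|^{1+\delta}$, however many zero divisors $A-A$ contains.

\subsection{Algebras}

Let $R$ be an algebra of any dimension, over a field whose characteristic is zero or exceeds $|A|^2$. Theorem \ref{main} with $\delta=1$ shows that $A$ is covered by $K^{O(1)}$ cosets of a nilpotent subalgebra, namely the linear span of $S$. Indeed, characteristic zero is covered by Theorem \ref{tf}, and in the other case the bound $|S/N|\le|A|^2$ forces $S=N$.

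\end{document}
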